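\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{\scshape Theorem}
\newtheorem{proposition}{\scshape Proposition}
\newtheorem{lemma}{\scshape Lemma}
\theoremstyle{definition}
\newtheorem{definition}{\scshape Definition}
\newtheorem{remark}{\scshape Remark}

\def\div{\operatorname{div}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\of{{\Omega^f}}
\def\os{{\Omega^s}}
\def\oft{{\Omega^f(t)}}
\def\g{\Gamma}
\def\ve{\varepsilon}
\def\bA{\mathbb{A}}\def\bB{\mathbb{B}}\def\bE{\mathbb{E}}\def\bF{\mathbb{F}}
\def\bG{\mathbb{G}}\def\bL{\mathbb{L}}\def\bS{\mathbb{S}}
\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}\def\cP{\mathcal{P}}\def\cT{\mathcal{T}}\def\cZ{\mathcal{Z}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Almost sure existence and generic non-existence of weak solutions for the moving interface problem between Navier-Stokes and linear elasticity}
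\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract.} {\small We study finite energy weak solutions for a three dimensional Navier-Stokes fluid coupled, across a moving interface, to a solid governed by the linear wave equation or by the Lam\'e system. There is no damping and no regularizing term. The setting is horizontally periodic and the interface is initially flat. Given any datum of finite energy, we prove that a weak solution exists locally in time for almost every choice of signs of its horizontal Fourier modes. The interface of this solution is of class $C^{1,\alpha}$, although the energy only bounds it in $H^{1/2}$. For a solid of infinite depth we obtain solutions for all positive time, some of arbitrarily large energy. We then show that exceptional data cannot be avoided: for a residual set of finite energy data, no weak solution with a uniformly bi-Lipschitz fluid domain exists on any time interval.}

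\section{Introduction}

A viscous fluid interacting with a solid obeys an energy law, and it is natural to look for solutions having only the regularity given by this law, as Leray did for the fluid alone. Since the fluid domain is one of the unknowns, the difficulty depends on how well the energy controls the interface.

For rigid bodies, weak solutions were constructed in \cite{DE}, \cite{Fe}, among others. They are also known for plates and shells \cite{CDEG}, \cite{G}, \cite{LR}, for a thick wall separated from the fluid by a thin elastic layer \cite{MC}, and for viscoelastic solids whose energy contains second gradients \cite{BKS}. In each of these models the energy gives the interface a modulus of continuity.

This fails for a three dimensional solid governed by the wave equation or the Lam\'e system. The energy bounds the displacement of the interface in $H^{1/2}$ only, which does not even define a surface. Weak solutions are available when the interface is frozen \cite{BGLT}. With a moving interface, the existing theory concerns strong solutions. Local existence goes back to Coutand and Shkoller \cite{CS1}, \cite{CS2}, and the regularity was lowered in \cite{RV}, \cite{BGT}, \cite{KLT}. The last of these papers requires a fluid velocity in $H^{3/2+\epsilon}$ and a solid velocity in $H^{1+\epsilon}$. Small smooth solutions are global when the solid is damped, see \cite{KO}, \cite{IK} and their references. Coutand \cite{C} removed the damping for a periodic layer, with displacement in $H^3$. He notes there that the existence of weak solutions for these classical models is an open question.

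We address this question for periodic layers with an initially flat interface. The answer is positive in the sense of measure and negative in the sense of Baire. Theorem \ref{thm1} gives a weak solution for almost every choice of signs of the horizontal Fourier modes of an arbitrary finite energy datum. Changing these signs does not alter the energy or any $H^s$ norm. Theorem \ref{thm2} gives solutions for all positive time when the solid is infinitely deep. Theorem \ref{thm3} shows that a residual set of data has no weak solution on any time interval. This persists for data having $s<\frac12$ more derivatives than the energy requires, and the value $\frac12$ is optimal.

Our definition of weak solution asks the fluid domain to be uniformly bi-Lipschitz, so that the no-slip condition has its usual meaning. Theorem \ref{thm3} does not exclude generalized solutions whose interface degenerates at once. For a solid of finite depth, our existence result is only local in time.

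The interface is smoother than the energy predicts for the following reason. The traction of a finite energy wave on a flat boundary is square integrable, and it oscillates in time at least as fast as in space. The fluid responds with a velocity gradient of the size of this traction. The slope of the interface is a time integral of that gradient, and so gains a derivative. To use this gain in the nonlinear problem, we shift the theory of strong solutions of the Stokes system down by slightly more than half a time derivative. The estimates then close provided that the horizontal variables are measured in $L^p$ with $p>4$. Random signs supply this integrability.

Several ingredients are borrowed. The $L^2$ bound on the traction is the hidden regularity of \cite{LLT}, which was applied to fluid-structure problems in \cite{BGLT} and combined with maximal regularity in \cite{RV}, \cite{KLT}. As in \cite{C}, we describe the fluid domain by an elliptic extension of the interface displacement. The use of random data at supercritical regularity is due to Bourgain \cite{Bo} and Burq and Tzvetkov \cite{BT}. See \cite{NPS} for Navier-Stokes, and \cite{KC}, \cite{KOC} for a semilinear viscous wave equation modelling a membrane on a Stokes fluid in a fixed domain. Sun and Tzvetkov \cite{ST} showed, for semilinear waves, that almost sure well-posedness can coexist with a residual set of pathological data.

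The paper is organized as follows.

Sections \ref{notation} and \ref{description} contain the notations, the equations and the definition of weak solutions. In Section \ref{ALE} we write the problem on a fixed domain and state the three Theorems.

In Section \ref{solid} we estimate the traction exerted by the solid. Section \ref{crucial} contains the main linear estimate, and Section \ref{nonlinear} treats the nonlinear terms.

Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{existence}. Theorem \ref{thm3} is proved in Section \ref{nonexistence}, which is independent of Sections \ref{solid} to \ref{existence}.

\section{Notations}\label{notation}

\subsection{The reference domains}

We write $x=(x_h,x_3)$ with $x_h\in\T^2=(\R/2\pi\mathbb Z)^2$, and $d_1,d_2,d_3$ for the canonical basis. For $0<h_s\le\infty$,
$$\of=\T^2\times(0,1),\quad \os=\T^2\times(-h_s,0),\quad \g=\{x_3=0\},\quad \g_{top}=\{x_3=1\},\quad \g_B=\{x_3=-h_s\}.$$
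Conditions on $\g_B$ are omitted if $h_s=\infty$. The average of $f$ over $\g$ is $m(f)$. We set $(\nabla w)_{ij}=\partial_jw_i$ and take the divergence of a matrix row by row. The indicator function of $\{t>0\}$ is $1_+$, and the Dirac mass at $t=0$ is $\delta_0$.

\subsection{Fourier and Laplace variables}

The variable dual to $x_h$ is $\xi$. The Laplace variable dual to $t$ is $z$, with $\Re z\ge0$, and $z=i\tau$ corresponds to the Fourier transform. We set
$$\jb z=(1+|z|^2)^{1/2},\qquad \rho=(\jb z+|\xi|^2)^{1/2}.$$
When $\xi$ is fixed, $\nabla$ means $(i\xi,\partial_3)$, a prime means $\partial_3$, and $\|\cdot\|$ is the $L^2$ norm in $x_3$.

\subsection{Function spaces}

We fix $p$, $\delta$ and $\beta$ with
\begin{equation}\label{exponents}
4<p<\infty,\qquad 0<6\delta<\frac12-\frac2p,\qquad \beta=\frac12+\delta.
\end{equation}
The following spaces consist of distributions defined for all $t\in\R$. The norm in time is taken first:
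\begin{align*}
\bL^\mu&=L^p\big(\T^2;L^2(0,1;H^\mu(\R))\big), & \bB^\mu&=C\big(\overline\of;H^\mu(\R)\big),\\
\bG&=\{G\in\bL^{-\delta}:\ \nabla G\in\bL^{-\beta}\}, & \bA&=\{a\in\bB^{1/2+2\delta}:\ \nabla a\in\bL^{1/2-\delta}\},\\
\bS&=\{\sigma:\ \rho^{1/2}\sigma\in L^p(\T^2;H^{-\beta}(\R))\}.
\end{align*}
Velocity gradients will lie in $\bG$, geometric coefficients in $\bA$, and tractions on $\g$ in $\bS$. Constants in $\lesssim$ may depend on $p$, $\delta$ and the physical parameters, but never on $\xi$ or $z$.

\section{Description of the problem, weak solutions}\label{description}

\subsection{The equations}

The viscous stress $S$ and the elastic stress $\Sigma$ may each take either of two forms:
$$S(G)=\nu G\ \text{ or }\ \nu(G+G^T),\qquad \Sigma(G)=\lambda G\ \text{ or }\ \lambda(G+G^T)+\lambda'(\operatorname{tr}G)I,$$
with $\nu,\lambda>0$ and $\lambda'\ge0$. The first choices give the model of \cite{C}. The second ones give the Cauchy stress and the Lam\'e system. The largest wave speed is $c=\sqrt\lambda$ or $c=\sqrt{2\lambda+\lambda'}$ respectively. Korn's inequality in a half-space gives, for every $\xi\in\R^2$ and every $w$ in $H^1$ of a half-line,
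\begin{equation}\label{korn}
\int S(\nabla w):\overline{\nabla w}\,dx_3\gtrsim\|\nabla w\|^2,\qquad \int\Sigma(\nabla w):\overline{\nabla w}\,dx_3\ge c_0^2\|\nabla w\|^2\qquad(c_0>0).
\end{equation}

Let $\eta$ be the displacement of the solid. The fluid, of velocity $u$ and pressure $\mathsf p$, occupies the region $\oft$ between $\g(t)=(\mathrm{Id}+\eta)(\g,t)$ and $\g_{top}$. The gravity constant is $g\ge0$, with $g=0$ if $h_s=\infty$. The equations are
\begin{subequations}\label{fsi}
\begin{alignat}{2}
u_t+u\cdot\nabla u-\div S(\nabla u)+\nabla\mathsf p&=-gd_3,\quad \div u=0\qquad&&\text{in }\oft,\\
\eta_{tt}-\div\Sigma(\nabla\eta)&=-gd_3&&\text{in }\os,\label{wave}\\
u\circ X&=\eta_t&&\text{on }\g,\\
\big[(S(\nabla u)-\mathsf pI)\circ X\big](\partial_1X\times\partial_2X)&=\Sigma(\nabla\eta)d_3&&\text{on }\g,
\end{alignat}
\end{subequations}
where $X=\mathrm{Id}+\eta$ on $\g$. We impose $u=0$ on $\g_{top}$, $\eta=0$ on $\g_B$, and $(u,\eta,\eta_t)=(u_0,\eta_0,\eta_1)$ at $t=0$. We call $\Sigma(\nabla\eta)d_3|_\g$ the \emph{traction} of $\eta$, and we set
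$$E^s[\eta]=\frac12\int_\os|\eta_t|^2+\Sigma(\nabla\eta):\nabla\eta\,dx.$$

\subsection{Finite energy data and random signs}

The energy space $\cH$ consists of the triples $(u_0,\eta_0,\eta_1)\in L^2(\of)\times H^1_0(\os)\times L^2(\os)$ with $\div u_0=0$, and $u_0\cdot d_3=0$ on $\g_{top}$. The condition $\eta_0|_\g=0$ says that the initial interface is $\g$. The energies of the horizontal Fourier modes are
$$E^f_\xi=\|\hat u_0(\xi)\|^2,\qquad E^s_\xi=\|\nabla\hat\eta_0(\xi)\|^2+\|\hat\eta_1(\xi)\|^2.$$
Let $\omega_\xi=\omega_{-\xi}$ be equal to $\pm1$ with probability $\frac12$, independently for distinct pairs $\{\xi,-\xi\}$. The \emph{randomization} of a datum is obtained by multiplying its mode $\xi$ by $\omega_\xi$. It belongs to $\cH$ and has the same energy.

For $0\le s<\frac12$, we let $\cH^s$ be the closure in $H^s(\of)\times H^{1+s}(\os)\times H^s(\os)$ of the smooth compactly supported triples with $\div u_0=0$. In particular $\cH^0$ is the subspace of $\cH$ where $u_0\cdot d_3=0$ on $\g$. Randomization preserves each $\cH^s$.

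\subsection{Weak solutions}

\begin{definition}\label{weak}
A \emph{weak solution} of (\ref{fsi}) on $[0,T)$ is a pair $(u,\eta)$ with the following properties.
\begin{enumerate}
\item $\eta\in L^\infty_{loc}([0,T);H^1(\os))$, $\eta_t\in L^\infty(0,T;L^2(\os))$, $\eta=0$ on $\g_B$, and $\eta(0)=\eta_0$.
\item There are $M<\infty$ and a continuous map $X:\R^2\times[0,1]\times[0,T)\to\{x_3\le1\}$, with $X-\mathrm{Id}$ periodic and equal to $\eta$ on $\g$, such that each $X(\cdot,t)$ is $M$-bi-Lipschitz and maps $\g_{top}$ onto itself. We set $\oft=X(\of,t)$.
\item $v=u\circ X\in L^\infty(0,T;L^2(\of))\cap L^2(0,T;H^1(\of))$. Moreover $\div u=0$, $v=0$ on $\g_{top}$, and $v=\partial_t(\eta|_\g)$ on $\g$.
\item Let $\phi$ be smooth, divergence free and zero on $\g_{top}$. Let $\zeta\in H^1(\os\times(0,T))$ be zero on $\g_B$ and equal to $\phi\circ X$ on $\g$. If both vanish for $t$ near $T$, then
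\begin{multline}\label{weakform}
\int_0^T\!\!\int_\oft u\cdot\phi_t+(u\otimes u-S(\nabla u)):\nabla\phi-g\phi_3
+\int_0^T\!\!\int_\os\eta_t\cdot\zeta_t-\Sigma(\nabla\eta):\nabla\zeta-g\zeta_3\\
+\int_\of u_0\cdot\phi(0)+\int_\os\eta_1\cdot\zeta(0)=0.
\end{multline}
\item For almost every $t$, with $E_0$ the value of $\frac12\|u\|_{L^2}^2+E^s[\eta]$ on the initial datum,
\begin{equation}\label{energy}
\frac12\int_\oft|u|^2+E^s[\eta](t)+\int_0^t\!\!\int_{\Omega^f(\cdot)}S(\nabla u):\nabla u\le E_0-g\int_0^t\Big(\int_{\Omega^f(\cdot)}u_3+\int_\os\partial_t\eta_3\Big).
\end{equation}
\end{enumerate}
\end{definition}

\section{Arbitrary Lagrangian formulation and statement of the results}\label{ALE}

\subsection{The solid as a boundary operator}

For $\Re z>0$, or for $|z|<c_0|\xi|$, and for $\gamma\in\mathbb C^3$, the problem
\begin{equation}\label{dtn}
z^2w-\div\Sigma(\nabla w)=0\ \text{ in }(-\infty,0),\qquad w(0)=\gamma,
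\end{equation}
has a unique solution in $H^1$, by (\ref{korn}) and Lax-Milgram. We define the matrices
$$N(z,\xi)\gamma=\Sigma(\nabla w)(0)\,d_3,\qquad N_0(\xi)=N(0,\xi),\qquad Z(z,\xi)=\frac{N(z,\xi)-N_0(\xi)}z,$$
with $N_0(0)=0$. Lemma \ref{lemN} will show that $Z$ is bounded and holomorphic for $\Re z>0$. Its boundary values, which exist almost everywhere, thus define a bounded operator $\cZ$ on $L^2(\g\times\R)$. This operator is \emph{causal}: inputs which agree for $t<t_0$ have outputs which agree for $t<t_0$.

We extend $(\eta_0,\eta_1)$ by zero to $\{x_3<0\}$. The \emph{free wave} is the solution of (\ref{wave}) in this half-space, for $t\in\R$, with these data, without gravity, and with zero displacement on $\g$. We denote its traction by $\sigma^0$.

\subsection{The problem on the reference domain}

Our unknown is $U=(v,q,\gamma)$. Here $v$ and $q$ are the velocity and the pressure transported to $\of$, and $\gamma$ is the displacement of the interface minus its average. The space $\bE$ consists of the triples such that
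\begin{gather*}
v\in\bL^{1/2-\delta},\quad \nabla v\in\bG,\quad q,\nabla q\in\bL^{-\beta},\quad q|_\g\in\bS,\quad |\nabla_h|^{3/2}\gamma\in L^p(\T^2;H^{1/2-\delta}(\R)),\\
v|_{\g_{top}}=0,\qquad m(\gamma)=0,\qquad \gamma_t=v|_\g-m(v).
\end{gather*}
Let $\Delta^{-1}$ invert the Laplacian in $\of$, with Dirichlet condition on $\g$ and Neumann condition on $\g_{top}$. The space $\bF$ consists of the triples $(f,k,\sigma)$ such that
$$f\in\bL^{-\beta},\qquad k,\nabla k\in\bL^{-\beta},\qquad \nabla\Delta^{-1}k\in\bL^{1/2-\delta},\qquad\sigma\in\bS.$$
Both are Banach spaces for their natural norms. Time translations act on them isometrically and strongly continuously.

Let $\cP$ be the harmonic extension from $\g$ to $\of$ which vanishes on $\g_{top}$. To $U\in\bE$ we associate
\begin{gather*}
\ell=-m\big(\gamma_3\det(I+\nabla_h\gamma_h)\big),\qquad \psi=\cP\gamma+(1-x_3)\ell\,d_3,\qquad b=\cP\gamma_t+\big(m(v_h),(1-x_3)m(v_3)\big),\\
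A=(I+\nabla\psi)^{-1},\qquad J=\det(I+\nabla\psi),\qquad a=JA^T.
\end{gather*}
The fluid domain will be described by the map
\begin{equation}\label{X}
X=\mathrm{Id}+\psi+\Big(\int_0^tm(v_h)\,dt,\,0\Big).
\end{equation}
The vertical shift $\ell$ is dictated by conservation of volume. We will check that $X_t=b$ for solutions. We define $\cF=(\cF_1,\cF_2,\cF_3)$ by
\begin{subequations}\label{F}
\begin{align}
\cF_1(U)&=v_t+\nabla v\,A(v-b)-J^{-1}\div\big(S(\nabla v\,A)a\big)+A^T\nabla q,\\
\cF_2(U)&=a:\nabla v=\div(a^Tv),\\
\cF_3(U)&=\big(S(\nabla v\,A)-qI\big)a\,d_3\big|_\g-N_0\gamma-\cZ(v|_\g),
\end{align}
\end{subequations}
where the second line uses Piola's identity. We will solve (\ref{fsi}) on $[0,T)$, for $T\le h_s/c$, by solving
\begin{equation}\label{ale}
\cF(U)=\big(u_0\delta_0-g1_+d_3,\ 0,\ 1_+(\sigma^0+cgt\,d_3)\big)\quad\text{for }t<T.
\end{equation}
Since $\beta>\frac12$, we have $\delta_0\in H^{-\beta}(\R)$. This is why the initial velocity can be treated as a force, and why no compatibility condition appears.

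\subsection{Statement of the Theorems}

\begin{theorem}[Almost sure existence]\label{thm1}
Let $(u_0,\eta_0,\eta_1)\in\cH$ and $0<\alpha<\frac12$. Almost surely, the randomized datum admits a weak solution on some interval $[0,T)$, $T>0$, with $\eta|_\g\in L^\infty(0,T;C^{1,\alpha}(\g))$.

If $\sum_\xi\jb\xi^{2s}(E^f_\xi+E^s_\xi)<\infty$ for some $s>\frac12$, a local weak solution exists for every choice of signs.
\end{theorem}

\begin{theorem}[Existence for all positive time]\label{thm2}
Let $h_s=\infty$ and $g=0$. For a datum in $\cH$, set $\cE=\sum_\xi(E^f_\xi+E^s_\xi)$. If $\eta_0$ and $\eta_1$ vanish for $x_3>-1$, one may take instead
\begin{equation}\label{weighted}
\cE=\sum_\xi\big(E^f_\xi+\jb\xi^{-1/8}E^s_\xi\big).
\end{equation}
There is $C$, independent of the datum, such that with probability at least $1-Ce^{-1/(C\cE)}$ the randomized datum admits a weak solution on $[0,\infty)$. As $t\to\infty$, outside a null set of times, this solution satisfies
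$$\|u\|_{L^2(\oft)}\to0,\qquad \|\eta-(m(\eta_h),0)\|_{C^1(\g)}\to0.$$
\end{theorem}

\begin{theorem}[Generic non-existence]\label{thm3}
Let $0\le s<\frac12$. The data in $\cH^s$ which admit a weak solution on some interval $[0,T)$, $T>0$, form a meagre subset of $\cH^s$. In particular, there are data of arbitrarily small energy with no weak solution.
\end{theorem}

\begin{remark}
The quantity (\ref{weighted}) is small for elastic waves of any given energy, provided that their horizontal frequencies are high enough and that $u_0$ is small. Theorem \ref{thm2} therefore gives global solutions of arbitrarily large energy.
\end{remark}

\begin{remark}
The solutions of Theorems \ref{thm1} and \ref{thm2} are unique in the class where they are constructed, see Remark \ref{unique}. We do not claim uniqueness among all weak solutions.
\end{remark}

\section{Estimates for the traction exerted by the solid}\label{solid}

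Let $Q(G)=\Sigma(G):\overline G$. At fixed $\xi$, integration by parts gives, for $w\in H^2(-\infty,0)$,
\begin{equation}\label{rellich}
2\Re\int_{-\infty}^0\div\Sigma(\nabla w)\cdot\overline{w'}\,dx_3=Q\big(w'(0)\otimes d_3\big)-Q\big(w(0)\otimes(\xi,0)\big).
\end{equation}
Note that $Q(y\otimes d_3)\ge\lambda|y|^2$.

\subsection{The traction generated by the motion of the interface}

\begin{lemma}\label{lemN}
For $\xi\ne0$, the matrix $N_0$ is smooth, homogeneous of degree one and Hermitian, with $N_0\gtrsim|\xi|$. For $\Re z>0$ we have $\Re(\bar zN\gamma\cdot\bar\gamma)\ge0$, and $Z$ is holomorphic in $z$ with $|Z|\lesssim1$.
\end{lemma}

\begin{proof}
The matrix $N$ is smooth in $\xi$ and holomorphic in $z$. By scaling it is homogeneous of degree one in $(z,\xi)$. Testing (\ref{dtn}) with $w$ gives $N\gamma\cdot\bar\gamma=z^2\|w\|^2+\int Q(\nabla w)$. With (\ref{korn}) and $|\xi||\gamma|^2\le\|\nabla w\|^2$, this proves the statements on $N_0$. It also gives
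\begin{equation}\label{passive}
\Re(\bar zN\gamma\cdot\bar\gamma)=\Re z\,\Big(|z|^2\|w\|^2+\int Q(\nabla w)\Big)\ge0.
\end{equation}
The left side of (\ref{rellich}) equals $\Re(z^2)|\gamma|^2-2\Im(z^2)\Im\int w\cdot\overline{w'}$. Since $|\Im z^2|\le2|z|\Re z$, we deduce from (\ref{passive}) that
$$|w'(0)|^2\lesssim(|z|^2+|\xi|^2)|\gamma|^2+|z||N\gamma||\gamma|.$$
As $|N\gamma|\lesssim|w'(0)|+|\xi||\gamma|$, it follows that $|N|\lesssim|z|+|\xi|$. This bounds $Z$ for $|z|\ge c_0|\xi|/2$. For $|z|\le c_0|\xi|/2$, the derivative $\partial_zN$ is bounded by smoothness and homogeneity, and so is $Z$.
\end{proof}

\subsection{The traction of the free wave}

\begin{lemma}\label{lemfree}
The mode $\sigma^0_\xi$ of $\sigma^0$ satisfies
$$\|\sigma^0_\xi\|_{L^2(\R)}^2\lesssim E^s_\xi,\qquad \|\rho^{1/2}(1_+\sigma^0_\xi)\|^2_{H^{-\beta}(\R)}\lesssim E^s_\xi.$$
If $\eta_0$ and $\eta_1$ vanish for $x_3>-1$, the second bound improves to $\jb\xi^{-2\delta}E^s_\xi$.
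\end{lemma}

\begin{proof}
By density we may assume the data smooth and compactly supported. For the mode $w$ of the free wave, (\ref{rellich}) reads $Q(w'(0)\otimes d_3)=2\frac d{dt}\Re\int w_t\cdot\overline{w'}$. Conservation of energy gives the first bound.

By (\ref{korn}), the Dirichlet operator $-\div\Sigma(\nabla\cdot)$ on this mode is bounded below by $c_0^2|\xi|^2$. By the spectral theorem, the Fourier transform in time of $\sigma^0_\xi$ is therefore supported in $|\tau|\ge c_0|\xi|$. We must estimate
$$\int_\R\rho\,\jb\tau^{-2\beta}\,\big|\widehat{1_+\sigma^0_\xi}(\tau)\big|^2d\tau.$$
For $|\tau|\ge c_0|\xi|/2$ the weight is $\lesssim\jb\xi^{-2\delta}$, and we use the first bound. For $|\tau|<c_0|\xi|/2$ we have $\rho\lesssim|\xi|$, and by Cauchy-Schwarz
$$\big|\widehat{1_+\sigma^0_\xi}(\tau)\big|\lesssim\int_{|\tau'|\ge c_0|\xi|}\frac{|\widehat{\sigma^0_\xi}(\tau')|}{|\tau-\tau'|}\,d\tau'\lesssim|\xi|^{-1/2}\|\sigma^0_\xi\|_{L^2}.$$
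As $2\beta>1$, the second bound follows.

Under the additional assumption, $\sigma^0$ vanishes for $|t|<1/c$. Hence $1_+$ can be replaced by a fixed smooth step function. The kernel $|\tau-\tau'|^{-1}$ above is then replaced by a rapidly decreasing one, and the region $|\tau|<c_0|\xi|/2$ contributes $O(\jb\xi^{-1}E^s_\xi)$.
\end{proof}

\subsection{The solid with a prescribed interface}

\begin{lemma}\label{lemsolid}
Let $T\le h_s/c$ be finite, and let $Y\in H^1(\g\times(0,T))$ vanish at $t=0$. Equation (\ref{wave}), with data $(\eta_0,\eta_1)$, $\eta=Y$ on $\g$ and $\eta=0$ on $\g_B$, has a solution in $C([0,T];H^1)\cap C^1([0,T];L^2)$. With
$$\cT=\sigma^0+cgt\,d_3+N_0Y+\cZ Y_t\in L^2(\g\times(0,T)),$$
it satisfies
\begin{equation}\label{solidenergy}
E^s[\eta](t)=E^s[\eta](0)-g\int_0^t\!\!\int_\os\partial_t\eta_3+\int_0^t\!\!\int_\g\cT\cdot Y_t.
\end{equation}
For all $\zeta\in H^1(\os\times(0,T))$ vanishing on $\g_B$ and near $t=T$, it also satisfies
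\begin{equation}\label{solidweak}
\int_0^T\!\!\int_\os\big(\eta_t\cdot\zeta_t-\Sigma(\nabla\eta):\nabla\zeta-g\zeta_3\big)+\int_\os\eta_1\cdot\zeta(0)=-\int_0^T\!\!\int_\g\cT\cdot\zeta.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\eta_0,\eta_1$ are smooth with compact support, and that $Y$ is smooth and vanishes near $t=0$. Then $\eta$ is the sum of the waves generated by the initial data, by gravity and by $Y$. By finite speed of propagation, their tractions for $t<h_s/c$ are the same as in the half-space. The first traction is $\sigma^0$. The second wave is $\frac g2\big((t+x_3/c)_+^2-t^2\big)d_3$ near $\g$, with traction $cgt\,d_3$. The third traction is $N_0Y+\cZ Y_t$, by Laplace transform. Both identities follow by integration by parts.

By Lemmas \ref{lemN} and \ref{lemfree}, $\cT\in L^2$ depends continuously on $(\eta_0,\eta_1,Y)$. By (\ref{solidenergy}) applied to differences, so does $\eta$. We conclude by density.
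\end{proof}

\section{A crucial estimate of negative order in time for the linearized problem}\label{crucial}

For $j\in\{0,1\}$ we set
$$\cL_jU=\Big(v_t-\div S(\nabla v)+\nabla q,\ \ \div v,\ \ (S(\nabla v)-qI)d_3|_\g-N_0\gamma-j\cZ(v|_\g)\Big).$$
The linearization of $\cF$ at $0$ is $\cL_1$. In $\cL_0$, only the static response of the solid is kept. This Section proves the following.

\begin{proposition}\label{linear}
$\cL_1$ is an isomorphism from $\bE$ onto $\bF$, and its inverse is causal.
\end{proposition}

\subsection{The estimate at fixed frequency}

Let $\Re z\ge0$, excluding on the imaginary axis the null set where $Z$ has no boundary value. Let $|\xi|\ge\frac12$ or $\xi=0$. The equation $\cL_jU=(f,k,\sigma)$ becomes
\begin{subequations}\label{ode}
\begin{gather}
zv-\div S(\nabla v)+\nabla q=f,\qquad \div v=k\qquad\text{in }(0,1),\qquad v(1)=0,\label{ode.a}\\
(S(\nabla v)-qI)(0)\,d_3=\sigma+N_0\gamma+jZv(0),\label{ode.b}
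\end{gather}
\end{subequations}
with $z\gamma=v(0)$ if $\xi\ne0$, and $\gamma=0$ if $\xi=0$. We introduce
\begin{align*}
[U]&=\jb z\|v\|+\jb z^{1/2}\|\nabla v\|+\|\nabla^2v\|+\|q\|+\|\nabla q\|+\rho^{1/2}|q(0)|+\jb z|\xi|^{3/2}|\gamma|,\\
D&=\|f\|+\|k\|+\|\nabla k\|+\jb z\|\nabla\Delta^{-1}k\|+\rho^{1/2}|\sigma|.
\end{align*}
We will use repeatedly the trace inequality
\begin{equation}\label{trace}
r^{1/2}|w(0)|\lesssim r\|w\|+\|w'\|\qquad(r\ge\tfrac12).
\end{equation}
It gives $\rho^{3/2}|v(0)|+\rho^{1/2}|\nabla v(0)|\lesssim[U]$. With $\|\nabla\Delta^{-1}\div v\|\le\|v\|$, this shows that $D\lesssim[U]$.

\begin{lemma}\label{lemode}
Problem (\ref{ode}) has a unique solution, and $[U]\lesssim D$.
\end{lemma}

\begin{proof}
{\bf Step 1. Energy.} Testing with $v$ gives
\begin{equation}\label{odeenergy}
z\|v\|^2+\int S(\nabla v):\overline{\nabla v}+(N_0\gamma+jZv(0))\cdot\overline{v(0)}=I:=\int f\cdot\bar v+\int q\bar k-\sigma\cdot\overline{v(0)}.
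\end{equation}
The third term has nonnegative real part, by Lemma \ref{lemN}. Extending $v$ by zero for $x_3>1$ and using (\ref{korn}), we get $\jb\xi^2\|v\|^2\lesssim\|\nabla v\|^2\lesssim|I|$. For $|z|\ge1$, the third term is $O(\jb\xi|v(0)|^2)=O(\|\nabla v\|^2)$, so that $|z|\|v\|^2\lesssim|I|$. In all cases,
$$\rho^2\|v\|^2+\|\nabla v\|^2\lesssim|I|.$$
Let $\varphi=\Delta^{-1}k$. We have $|\xi|^2\|\nabla\varphi\|\le\|\nabla k\|$ and $\varphi'''=k'+|\xi|^2\varphi'$. Hence $\rho^2\|\nabla\varphi\|+\|\varphi'''\|\lesssim D$, and $\rho^{3/2}|\varphi'(0)|\lesssim D$ by interpolation and (\ref{trace}). Since
$$\int q\bar k=-\int\nabla q\cdot\overline{\nabla\varphi}-q(0)\overline{\varphi'(0)},$$
each term of $I$ is $\lesssim\rho^{-2}D[U]$. Therefore
\begin{equation}\label{D1}
D_1:=D+\rho^2\|v\|+\rho\|\nabla v\|\lesssim D+(D[U])^{1/2}.
\end{equation}

{\bf Step 2. Regularity.} We show that $[U]\lesssim D_1$. Note that $\div S(\nabla v)-\nu\Delta v$ is either $0$ or $\nu\nabla k$. From $v_3''=k'-i\xi\cdot v_h'$ we get $\|v_3''\|\lesssim D_1$. The vertical component of (\ref{ode.a}) then gives $\|q'\|\lesssim D_1$.

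If $\xi=0$, the horizontal components bound $v_h''$, and (\ref{ode.b}) bounds $\rho^{1/2}q(0)$, hence also $\|q\|$.

If $\xi\ne0$, let $\Pi=i\xi q$. We know that
$$\|\Pi-\nu v_h''\|\lesssim D_1,\qquad \|\Pi'\|\lesssim|\xi|D_1,\qquad |\xi|\|v_h'\|\lesssim D_1.$$
With $\chi=\min(1,|\xi|x_3,|\xi|(1-x_3))$, an integration by parts gives
$$\int\chi|\Pi|^2\lesssim D_1\|\Pi\|+\|v_h'\|\big(|\xi|\|\Pi\|+\|\Pi'\|\big)\lesssim D_1(\|\Pi\|+D_1).$$
Poincar\'e's inequality near the two endpoints gives $\|\Pi\|^2\lesssim\int\chi|\Pi|^2+|\xi|^{-2}\|\Pi'\|^2$. Hence $\|\nabla q\|+\|\nabla^2v\|\lesssim D_1$.

Now (\ref{ode.b}), the lower bound on $N_0$ and (\ref{trace}) with $r=|\xi|$ give $|\xi|^{3/2}|\gamma|\lesssim D_1$. Also $|z||\xi|^{3/2}|\gamma|=|\xi|^{3/2}|v(0)|\lesssim D_1$. Since $\rho^{1/2}|\xi|\lesssim\jb z|\xi|^{3/2}$, a second use of (\ref{ode.b}) gives $\rho^{1/2}|q(0)|\lesssim D_1$. Thus $[U]\lesssim D_1$, and (\ref{D1}) yields $[U]\lesssim D$.

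{\bf Step 3. Existence.} The differential equations form a linear first order system for the six unknowns $(v_h,v_h',v_3,q)$. For $\xi\ne0$ there are three more unknowns $\gamma$ and nine boundary conditions. For $\xi=0$ there are six boundary conditions. Uniqueness therefore implies existence.
\end{proof}

\subsection{Horizontal Fourier multipliers}

Consider Hilbert spaces carrying a family of equivalent norms $\|\cdot\|_\xi$, $|\xi|\ge\frac12$. A smooth family of operators $\mathcal M(\xi)$ between two such spaces is a \emph{symbol} if, for every multi-index $n$, the norm of $\partial_\xi^n\mathcal M(\xi)$ computed with the norms at $\xi$ is $O(|\xi|^{-|n|})$. Products of symbols are symbols. So is the inverse of a symbol, if it is uniformly bounded.

We call the norms \emph{admissible} if $\|y\|_\xi=\|\Lambda(\xi)y\|_H$, where $\Lambda$ is a symbol with values in a Hilbert space $H$ with a fixed norm. All these objects may depend on $\tau$, with uniform constants. Admissible norms induce the norm
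\begin{equation}\label{induced}
\big\|\jb\tau^{-\beta}\Lambda(-i\nabla_h)y\big\|_{L^p(\T^2;L^2(\R_\tau;H))}
\end{equation}
on functions of zero horizontal average.

\begin{lemma}\label{mikhlin}
A symbol between two spaces with admissible norms is bounded for the induced norms.
\end{lemma}

\begin{proof}
Let $\Lambda_1$ and $\Lambda_2$ define the two norms. The symbol $\Lambda_1^*\Lambda_1$ is an isometry from the first space onto its antidual, equipped with the dual norms. Hence $\Lambda_1^\dagger=(\Lambda_1^*\Lambda_1)^{-1}\Lambda_1^*$ is a symbol, and $\Lambda_1^\dagger\Lambda_1=I$. Then $\Lambda_2\mathcal M\Lambda_1^\dagger$ is a symbol between the fixed Hilbert spaces $L^2(\R_\tau;H_1)$ and $L^2(\R_\tau;H_2)$. Such a symbol is a bounded multiplier on $L^p(\T^2)$ for $1<p<\infty$, by the Hilbert space valued Mikhlin theorem and transference to the torus \cite[Chapter 5]{HNVW}.
\end{proof}

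Up to equivalence, the norms of $\bL^\mu$, $\bG$, $\bS$, $\bE$ and $\bF$ are of the form (\ref{induced}), the last two being induced by $[U]$ and $D$. Admissibility follows from the facts that $\partial_\xi\nabla$ is constant, that $|\xi|\|w\|\le\|\nabla w\|$, that $|\partial_\xi^n\rho|\lesssim\rho|\xi|^{-|n|}$, and that $\partial_\xi\Delta^{-1}=2\xi\Delta^{-2}$ with $|\xi|\|\nabla\Delta^{-1}w\|\le\|w\|$. The same facts and the homogeneity of $N_0$ show that $\cL_0$ is a symbol. Note that its domain, defined by $v(1)=0$ and $i\tau\gamma=v(0)$, does not depend on $\xi$.

On the mode $\xi=0$, the $L^p$ and $L^2$ norms are proportional and no multiplier theorem is needed. We thus obtain the following.
\begin{itemize}
\item[(M1)] $\cL_0:\bE\to\bF$ is an isomorphism, by Lemma \ref{lemode}.
\item[(M2)] The trace maps $\bG$ into $\bS$, by (\ref{trace}). It has the bounded right inverse $\sigma\mapsto e^{-\rho x_3}\sigma$.
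\item[(M3)] If $R$ vanishes on $\g_{top}$, then $\|\nabla\Delta^{-1}\div R\|_{\bL^\mu}\lesssim\|R\|_{\bL^\mu}$. Indeed this operator is the orthogonal projection $\Lambda\Lambda^\dagger$, where $\Lambda=\nabla$ acts on functions vanishing at $x_3=0$.
\item[(M4)] For $U\in\bE$ we have $\cP\gamma,\nabla\cP\gamma\in\bL^{1-\delta}$ and $\nabla^2\cP\gamma\in\bL^{1/2-\delta}$. Indeed $\cP$ has symbol $\sinh(|\xi|(1-x_3))/\sinh|\xi|$, and $(\jb\tau^{3/2}|\xi|^{1/2}+\jb\tau|\xi|^{3/2})|\gamma|\lesssim[U]$, using $i\tau\gamma=v(0)$ for $|\tau|\ge1$.
\end{itemize}

\subsection{Proof of Proposition \ref{linear}}

We only know that $Z$ is bounded, so Lemma \ref{mikhlin} does not apply to it. However, $\cZ$ acts on the velocity, which has one horizontal derivative more than a traction needs.

Let $\bE_2\supset\bE$ and $\bF_2\supset\bF$ be the spaces obtained by replacing $p$ with $2$. By the embedding $H^1(\T^2)\subset L^p(\T^2)$ for Hilbert space valued functions, and by Plancherel's theorem,
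\begin{equation}\label{gain}
\|\cZ(v|_\g)\|_\bS\lesssim\|\rho^{3/2}v|_\g\|_{L^2(\T^2;H^{-\beta})}\lesssim\|U\|_{\bE_2}.
\end{equation}
In particular $\cL_1:\bE\to\bF$ is bounded. By Lemma \ref{lemode} and Plancherel's theorem, $\cL_0$ and $\cL_1$ are isomorphisms from $\bE_2$ onto $\bF_2$. Given $\cD\in\bF$, let $U=\cL_1^{-1}\cD\in\bE_2$. Then $\cL_0U=\cD+(0,0,\cZ(v|_\g))$ belongs to $\bF$, by (\ref{gain}). By (M1), $U\in\bE$ and $\|U\|_\bE\lesssim\|\cD\|_\bF$.

For each $\xi$, the solution operator of (\ref{ode}) is holomorphic for $\Re z>0$, and Lemma \ref{lemode} is uniform in this half-plane. The weights are comparable to powers of $|1+z|$. Causality follows from the Paley-Wiener theorem.\qed

\section{Estimates for the nonlinear terms}\label{nonlinear}

\subsection{An embedding}

This is where the condition $p>4$ is used.

\begin{lemma}\label{embed}
Let $0<\alpha<\frac12-\frac2p-6\delta$. If $G\in\bL^\mu$ and $\nabla G\in\bL^{\mu-1/2}$, then $G\in C^\alpha(\overline\of;H^{\mu-1/2+3\delta}(\R))$, with the corresponding estimate.
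\end{lemma}

\begin{proof}
Let $\theta=\frac12+\frac2p<1$. Let $G_n$, $n\ge0$, be the Littlewood-Paley pieces of $G$ in time, viewed as functions on $\of$ with values in $L^2(\R)$. In $L^p_{x_h}L^2_{x_3}$, the norm of $G_n$ is $O(2^{-n\mu})$ and the norm of $\nabla G_n$ is $O(2^{-n\mu+n/2})$. For $r\le1$ we have the usual potential estimate
$$|G_n(x)|\lesssim r^{-3}\int_{B(x,r)\cap\of}|G_n|\,dy+\int_{B(x,r)\cap\of}\frac{|\nabla G_n(y)|}{|x-y|^2}\,dy.$$
The $L^2_{y_3}$ norm of $|y|^{-2}$ is $O(|y_h|^{-3/2})$, which is locally in $L^{p'}_{y_h}$ because $p>4$. By H\"older's inequality the two terms are $O(r^{-\theta}2^{-n\mu})$ and $O(r^{1-\theta}2^{-n\mu+n/2})$. The second bound also controls the oscillation of $G_n$ on balls of radius $r$. Taking $r=2^{-n/2}$ for the supremum and interpolating, we obtain
$$\|G_n\|_{C^\alpha(\overline\of;L^2(\R))}\lesssim2^{-n\mu+n(\theta+\alpha)/2}.$$
Since $(\theta+\alpha)/2<\frac12-3\delta$, we can sum over $n$.
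\end{proof}

Lemma \ref{embed} and (M4) give $\bG\subset\bB^{-1/2+2\delta}$ and, for $U\in\bE$,
\begin{equation}\label{bounds}
v\in\bB^{2\delta},\qquad \cP\gamma\in\bA,\qquad\nabla\cP\gamma\in\bA.
\end{equation}
We also have $b\in\bB^{2\delta}$, because the kernel of $\cP$ is positive with mass at most one. Since $H^{1/2+2\delta}(\R)\subset C^{2\delta}(\R)$, the function $\nabla\cP\gamma$ is uniformly $C^{2\delta}$ in $t$ and uniformly $C^\alpha$ in $x$.

\subsection{Products}

We recall the standard product law
$$H^{\mu_1}(\R)\cdot H^{\mu_2}(\R)\subset H^\mu(\R)\quad\text{if}\quad\mu_1+\mu_2>0,\quad\mu\le\min(\mu_1,\mu_2),\quad\mu<\mu_1+\mu_2-\tfrac12.$$
Applied at each point of $\of$, it shows that elements of $\bB^{1/2+2\delta}$ are multipliers of $\bL^\mu$ and of $\bB^\mu$ for $-\beta\le\mu\le\frac12+2\delta$. In particular $\bA$ is a Banach algebra. It also gives
\begin{equation}\label{products}
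\bL^{1/2-\delta}\cdot\bB^{-1/2+2\delta}\subset\bL^{-\beta},\qquad \bL^{-\delta}\cdot\bB^{2\delta}\subset\bL^{-\beta},
\end{equation}
the sum of the exponents being $\delta$ in both cases. By Leibniz's rule, the first of these inclusions and (M2),
\begin{equation}\label{module}
\bA\cdot\bG\subset\bG,\qquad \bA|_\g\cdot\bS\subset\bS.
\end{equation}

\begin{proposition}\label{ift}
There is $\ve_0>0$ such that $\cF$ is an analytic diffeomorphism from a neighbourhood $\mathcal U$ of $0$ in $\bE$ onto the ball $\{\|\cD\|_\bF<\ve_0\}$. Its inverse is causal and commutes with time translations.
\end{proposition}

\begin{proof}
By (\ref{bounds}), $\ell\in H^{1/2+2\delta}(\R)$, and $U\mapsto\nabla\psi$ is a continuous polynomial map from $\bE$ to $\bA$. Hence $A-I$, $a-I$ and $J^{-1}-1$ are analytic functions of $U$ near $0$, with values in $\bA$, and they vanish at $0$.

In $\cF_1$, the term $v_t$ lies in $\bL^{-\beta}$. So does the convective term, by (\ref{products}), since $A(v-b)\in\bB^{2\delta}$. By (\ref{module}) we have $S(\nabla v\,A)a\in\bG$. Its divergence and $\nabla q$ are thus in $\bL^{-\beta}$, a space on which $J^{-1}$ and $A^T$ act.

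For $\cF_2$, we have $a:\nabla v\in\bG$. Moreover $a^Tv\in\bL^{1/2-\delta}$ vanishes on $\g_{top}$, so (M3) bounds $\nabla\Delta^{-1}\cF_2$. Finally $\cF_3\in\bS$, by (M2), (\ref{module}) and (\ref{gain}).

Thus $\cF:\bE\to\bF$ is analytic near $0$, with $\cF(0)=0$ and differential $\cL_1$. Proposition \ref{linear} allows us to apply the inverse function theorem. The inverse is the limit of the iteration $U\mapsto\cL_1^{-1}(\cD-(\cF-\cL_1)(U))$ started at $0$. Each step commutes with time translations. Each step is also causal, because $\cF-\cL_1$ is local in time.
\end{proof}

We take $\ve_0$ so small that $\|\nabla\psi\|_{L^\infty}$ is small on $\mathcal U$. The map (\ref{X}) is then $2$-bi-Lipschitz, is increasing in the sense that $\partial_3X_3>0$, and maps $\g_{top}$ onto itself. Korn's inequality holds uniformly in $X(\of,t)$, by perturbation.

\section{Existence of weak solutions}\label{existence}

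\subsection{Recovery of the energy inequality}

The norm of $\bE$ controls neither the kinetic energy nor the dissipation. We recover them by approximation.

\begin{proposition}\label{recover}
Let $0<T\le h_s/c$. Suppose that $\|\cD\|_\bF<\ve_0$ and that $\cD$ agrees for $t<T$ with the right side of (\ref{ale}). Let $U=\cF^{-1}(\cD)$. Then there is a weak solution on $[0,T)$, with $X$ given by (\ref{X}) and $u=v\circ X^{-1}$.
\end{proposition}

\begin{proof}
{\bf Step 1. Regularization in time.} Let $\kappa_\ve\ge0$ be a mollifier supported in $(0,\ve)$, and let $U^\ve=\cF^{-1}(\kappa_\ve*\cD)$. Then $U^\ve\to U$ in $\bE$, and $U^\ve=0$ for $t<0$. The time translates of $\kappa_\ve*\cD$ form a smooth curve in $\bF$. Since $\cF^{-1}$ is smooth and commutes with translations, all time derivatives of $U^\ve$ belong to $\bE$. (This is the parameter trick of \cite{An}.) In particular $v^\ve$, $q^\ve$ and $\psi^\ve$ are smooth in time, with values in $H^2(\of)$, $H^1(\of)$ and $C^1(\overline\of)\cap H^2(\of)$ respectively.

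{\bf Step 2. The identity $X^\ve_t=b^\ve$ for $t<T$.} We drop the index $\ve$ in this Step. We must show that $\ell_t=m(v_3)$. On $\g$, let $n=ad_3=\partial_1X\times\partial_2X$. By periodicity, $m(n)=d_3$. The signed volume between $\g$ and the surface $x+\gamma+\ell d_3$ is $\int_\g(\gamma_3+\ell)n_3$, which is zero by the definition of $\ell$. Differentiating this volume in time gives $m(\gamma_t\cdot n)+\ell_t=0$. On the other hand, integrating $\div(a^Tv)=0$ over $\of$ gives $0=m(v\cdot n)=m(\gamma_t\cdot n)+m(v_3)$. This proves the claim.

By the chain rule, $u^\ve=v^\ve\circ(X^\ve)^{-1}$ is therefore a strong solution of the Navier-Stokes equations in $X^\ve(\of,t)$, and the interface moves with it. In reference coordinates, the force and the traction on the interface are
$$f^\ve=\kappa_\ve u_0-g(\kappa_\ve*1_+)d_3,\qquad \cT^\ve=\kappa_\ve*\big(1_+(\sigma^0+cgt\,d_3)\big)+N_0\gamma^\ve+\cZ(v^\ve|_\g).$$
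By (\ref{bounds}), $v^\ve\to v$ in $L^2(\of\times\R)$ and in $L^2(\g\times\R)$. Moreover $X^\ve\to X$ and $\nabla X^\ve\to\nabla X$ locally uniformly. Thus $Y=(X-\mathrm{Id})|_\g$ satisfies $Y_t=v|_\g$ and $Y(0)=0$. Let $\eta$ and $\cT$ be given by Lemma \ref{lemsolid} for this $Y$, on every finite subinterval. We have $\cT^\ve\to\cT$ in $L^2(\g\times(0,T))$.

{\bf Step 3. Energy.} With $K^\ve=\frac12\int_\of J^\ve|v^\ve|^2$, the energy identity of the fluid reads
\begin{equation}\label{fluidenergy}
K^\ve(t)+\int_0^t\!\!\int_{X^\ve(\of,\cdot)}S(\nabla u^\ve):\nabla u^\ve=\int_0^t\!\!\int_\of J^\ve f^\ve\cdot v^\ve-\int_0^t\!\!\int_\g\cT^\ve\cdot v^\ve.
\end{equation}
All terms on the right converge, except possibly the work of $\kappa_\ve u_0$. On $[0,\ve]$ we have $J^\ve\to1$ uniformly, and the other terms on the right tend to $0$. Hence, for $t\le\ve$,
$$K^\ve(t)\le y(t):=e_\ve+c_\ve\int_0^t\kappa_\ve\sqrt{2K^\ve},\qquad 0<e_\ve\to0,\quad c_\ve\to\|u_0\|_{L^2}.$$
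This gives $\frac d{dt}\sqrt{2y}\le c_\ve\kappa_\ve$. The work of $\kappa_\ve u_0$ is therefore at most $y(\ve)\le\frac12\|u_0\|_{L^2}^2+o(1)$.

It follows that $v^\ve$ is bounded in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$. We pass to the limit in (\ref{fluidenergy}) for almost every $t$, using weak lower semicontinuity of the dissipation. We then add (\ref{solidenergy}). The integrals over $\g$ cancel, and we obtain (\ref{energy}).

{\bf Step 4. Weak formulation.} For $\phi$ as in Definition \ref{weak},
$$\int_0^T\!\!\int_{X^\ve(\of,t)}\!u^\ve\cdot\phi_t+(u^\ve\otimes u^\ve-S(\nabla u^\ve)):\nabla\phi+\int_0^T\!\!\int_\of J^\ve f^\ve\cdot\phi\circ X^\ve=\int_0^T\!\!\int_\g\cT^\ve\cdot\phi\circ X^\ve.$$
After changing variables to $\of$, each term converges, by Step 2 and the weak convergence of $\nabla v^\ve$ in $L^2$. The force $\kappa_\ve u_0$ produces $\int_\of u_0\cdot\phi(0)$. Adding (\ref{solidweak}) gives (\ref{weakform}). The condition $\div u=0$ passes to the limit in the same way.
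\end{proof}

\subsection{The random data}

Let $\cD^\omega=(u_0\delta_0,0,1_+\sigma^0)$, computed from the randomized datum. The free wave evolves mode by mode, so $\cD^\omega$ is a Fourier series with random signs. We use the Khintchine inequality in a Hilbert space:
$$\Big(\mathbf E\,\big\|\textstyle\sum_n\omega_ny_n\big\|^r\Big)^{1/r}\le\sqrt r\,\Big(\sum_n\|y_n\|^2\Big)^{1/2}\qquad(r\ge2),$$
where the $\omega_n$ are independent signs. We apply it at each $x_h$, grouping $\xi$ with $-\xi$. By Minkowski's inequality and Lemma \ref{lemfree}, for $r\ge p$,
\begin{equation}\label{moments}
\big(\mathbf E\,\|\cD^\omega\|_\bF^r\big)^{1/r}\le C\sqrt{r\cE},\qquad \cE=\sum_\xi(E^f_\xi+E^s_\xi).
\end{equation}
If $\eta_0$ and $\eta_1$ vanish for $x_3>-1$, we may replace $E^s_\xi$ by $\jb\xi^{-2\delta}E^s_\xi$.

\subsection{Proof of Theorem \ref{thm1}}

Choose $p$ and $\delta$ with $\alpha<\frac12-\frac2p-6\delta$. By (\ref{moments}), $\cD^\omega\in\bF$ almost surely. The gravity terms in (\ref{ale}), cut off at $t=1$, are independent of $x$ and square integrable in time, so they also belong to $\bF$. Let $\cD$ be the sum of these terms and $\cD^\omega$.

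This element need not be small. However, it vanishes for $t<0$, so that
$$\cD_T=\cD-\cD(\cdot-T)$$
agrees with $\cD$ for $t<T$. By continuity of translations, $\|\cD_T\|_\bF\to0$ as $T\to0$. Proposition \ref{recover} applies to $\cD_T$ for $T$ small. The $C^{1,\alpha}$ bound was obtained after (\ref{bounds}).

Finally, suppose that $\sum_\xi\jb\xi^{2s}(E^f_\xi+E^s_\xi)<\infty$ with $s>\frac12$. Choose $p>4$ with $H^s(\T^2)\subset L^p(\T^2)$. Lemma \ref{lemfree} then gives $\cD^\omega\in\bF$ for every choice of signs, and we conclude as before.\qed

\begin{remark}\label{unique}
Let $U$ be the solution just constructed, and let $U'\in\bE$ vanish for $t<0$ and solve (\ref{ale}). Then $U'=U$ for $t<T$. Indeed, suppose that $V=U'-U$ vanishes for $t<t_0$, with $t_0<T$. For small $\ve>0$, the element $U+V-V(\cdot-\ve)$ lies in the open set $\mathcal U$ and agrees with $U'$ for $t<t_0+\ve$. By causality of $\cF^{-1}$, it also agrees with $U$ there.
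\end{remark}

\subsection{Proof of Theorem \ref{thm2}}

Take $p=20$ and $\delta=\frac1{16}$, which satisfy (\ref{exponents}). Then (\ref{moments}) holds with either definition of $\cE$. By enlarging $C$, we may assume that $\cE$ is small. Chebyshev's inequality, with $r$ a small multiple of $1/\cE$, shows that $\|\cD^\omega\|_\bF<\ve_0$ with probability at least $1-Ce^{-1/(C\cE)}$. On this event, Proposition \ref{recover} applies with $T=\infty$.

As $x$ ranges over $\overline\of$, the functions $\psi(x,\cdot)$ and $\nabla\psi(x,\cdot)$ range over a compact subset of $H^{1/2+2\delta}(\R)$. They therefore tend to $0$ uniformly as $t\to\infty$. This is the convergence of the interface.

For $t>2$, we use (\ref{fluidenergy}) between $t'$ and $t$, average over $t'\in(t-1,t)$, and let $\ve\to0$. For almost every $t$ we get
$$\|u\|^2_{L^2(\oft)}\lesssim\int_{t-1}^t\Big(\int_\of|v|^2+\int_\g|\cT||v|\Big).$$
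The right side tends to $0$, because $v$, $v|_\g$ and $\cT$ are square integrable on $(0,\infty)$.\qed

\section{Non-existence for generic data}\label{nonexistence}

We add to a smooth datum an elastic pulse which pulls on a patch of the interface of size $r$, with total force $F$, during a time $r$. The fluid must dissipate at least a multiple of $F^2$ to balance this force. If $F\gg r$, a Lipschitz interface cannot move far enough for the pulse to supply that much energy.

\subsection{The perturbed datum}

For $M\in\mathbb N$, let $\mathcal A_M\subset\cH^s$ be the set of data having a weak solution on $[0,1/M)$ with bi-Lipschitz constant at most $M$. It suffices to prove that $\mathcal A_M$ is nowhere dense.

Fix a smooth compactly supported datum $(u_*,\eta_{0*},\eta_{1*})$. Fix also a smooth function $B\ge0$, not identically zero, with compact support in $\{|x|<\sqrt\lambda,\ x_3<0\}$. For small $r>0$, set
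$$F=r^\theta\quad\text{with}\quad\tfrac12+s<\theta<1,\qquad V_r=Fr^{-2}B(x/r)\,d_1.$$
Then $\|V_r\|_{H^s}\lesssim r^{\theta-1/2-s}\to0$. We claim that, for $r$ small, no datum within distance $r$ of $(u_*,\eta_{0*},\eta_{1*}+V_r)$ belongs to $\mathcal A_M$. Since smooth compactly supported data are dense, this will prove Theorem \ref{thm3}.

Suppose that such a datum has a weak solution $(u,\eta)$ as in the definition of $\mathcal A_M$. From now on constants may depend on $M$, $B$ and the fixed smooth datum, but not on $r$ or on the solution.

Let $w$ solve (\ref{wave}) without gravity, with $w=0$ on $\partial\os$ and with data $(\eta_{0*},\eta_{1*}+V_r)$. It is smooth. For $r$ small, only the pulse reaches $\g$ before time $r$. By scaling, the traction of $w$ for $0\le t\le r$ is
\begin{equation}\label{pulse}
\sigma(x_h,t)=Fr^{-2}\,\Theta(x_h/r,t/r),
\end{equation}
where $\Theta$ is smooth, independent of $r$, and supported in a fixed disc $\{|y|\le R\}$. The horizontal integral of $w_1$ solves the one dimensional wave equation with speed $\sqrt\lambda$. D'Alembert's formula gives
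$$\Theta_0(t):=\int\Theta_1(y,t)\,dy=-\sqrt\lambda\int B(y,-\sqrt\lambda\,t)\,dy.$$
We can therefore fix $\chi\in C_c^\infty(0,1)$ with $\int\chi\Theta_0\ne0$.

The Sobolev inequality $H^1\subset L^6$ in $\oft$, and the trace inequality from $H^1$ into $L^4(\g)$ after composition with $X$, hold with constants depending only on $M$. The same is true of Korn's inequality $\|u\|_{H^1}\lesssim\|\nabla u+\nabla u^T\|_{L^2}+\|u\|_{L^2}$. Indeed the image of the periodic cell is a John domain, whose John constant and size are controlled by $M$, see \cite{DRS}.

\subsection{An upper bound for the relative energy}

Let $\mathsf d$ be the supremum of $|\eta|$ on $\g\times[0,r]$. As $\eta|_\g$ is Lipschitz in $x_h$, there is a time at which $|\eta|\ge\mathsf d/2$ on a disc of radius $\gtrsim\min(1,\mathsf d)$. Since $\eta|_\g=\int_0^tv$, we get
\begin{equation}\label{displacement}
\mathsf d^2\min(1,\mathsf d)\lesssim\sup_{t\le r}\|\eta(t)\|_{L^4(\g)}^2\le r\int_0^r\|v\|^2_{L^4(\g)}\,dt.
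\end{equation}
By (\ref{energy}) and Gronwall's lemma the last integral is bounded, so $\mathsf d\lesssim r^{1/3}$. For $t\le r$ the domain $\oft$ contains the strip $\{\mathsf d<x_3<1\}$, and hence the support of $u_*$.

We extend $u_*$ by zero and set $\tilde u=u-u_*$ and $\tilde\eta=\eta-w$. Then $v=\tilde u\circ X$ on $\g$. Let
$$W(t)=\frac12\int_\oft|\tilde u|^2+E^s[\tilde\eta](t)+\int_0^t\!\!\int_{\Omega^f(\cdot)}S(\nabla\tilde u):\nabla\tilde u,\qquad W=\operatorname*{ess\,sup}_{0<t<r}W(t).$$
With $e(t)=\|\tilde u\|_{H^1(\oft)}$, we have
\begin{equation}\label{e}
\int_0^re^2\,dt\lesssim W,\qquad\|\tilde u\|_{L^6}+\|v\|_{L^4(\g)}\lesssim e,\qquad \mathsf d^3\lesssim rW,
\end{equation}
the last bound coming from (\ref{displacement}).

The pair $(u_*,w_t)$, multiplied by a cutoff in time, is admissible in (\ref{weakform}), as both fields vanish on the interface. For almost every $t<r$ this gives
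$$\Big[\int u\cdot u_*+\int_\os\eta_t\cdot w_t\Big]_0^t=\int_0^t\!\!\int(u\otimes u-S(\nabla u)):\nabla u_*-gu_{*3}+\int_0^t\!\!\int_\os\eta_t\cdot w_{tt}-\Sigma(\nabla\eta):\nabla w_t-g\partial_tw_3.$$
Differentiating in time Green's formula $\int_\os\Sigma(\nabla\eta):\nabla w=-\int_\os\eta\cdot w_{tt}+\int_\g\sigma\cdot\eta$, we also have
$$\Big[\int_\os\Sigma(\nabla\eta):\nabla w\Big]_0^t=\int_0^t\!\!\int_\os\big(\Sigma(\nabla\eta):\nabla w_t-\eta_t\cdot w_{tt}\big)+\int_0^t\!\!\int_\g\sigma\cdot v.$$
We subtract these two identities from (\ref{energy}). Since $E^s[w]$ is conserved and the initial relative energy is $O(r^2)$, we obtain
$$W(t)\le Cr^2-\int_0^t\!\!\int_\g\sigma\cdot v-\int_0^t\!\!\int_{\Omega^f(\cdot)}\big(u\otimes u:\nabla u_*+S(\nabla u_*):\nabla\tilde u+g\tilde u_3\big)-g\int_0^t\!\!\int_\os\partial_t\tilde\eta_3.$$
We have $\int u_*\otimes u_*:\nabla u_*=0$, and the viscous term can be integrated by parts onto $u_*$. Recalling that $g=0$ if $h_s=\infty$, the last two integrals are $O(r(W^{1/2}+W))$. In the integral over $\g$, we write $v=\partial_t\eta$ and integrate by parts in time. By (\ref{pulse}), it is $O(F\mathsf d)$. Hence
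$$W\lesssim r^2+F(rW)^{1/3}+r(W^{1/2}+W).$$
For $r$ small, Young's inequality and $F\ge r$ yield
\begin{equation}\label{upper}
W\lesssim F^{3/2}r^{1/2}.
\end{equation}

\subsection{A lower bound from the balance of momentum}

We construct a test function which follows the patch on which the pulse acts. Let $y_0(t)$ be the average of $X(x_h,0,t)$ over $|x_h|\le r$. By H\"older's inequality and (\ref{e}), $|\dot y_0|\lesssim r^{-1/2}e$. By mollification we find a smooth curve $y$ on $[0,r]$ with
\begin{equation}\label{centre}
|y-y_0|\le r,\qquad\int_0^r|\dot y|^2\,dt\lesssim r^{-1}W.
\end{equation}
There is $R_1$, independent of $r$, such that $|X(x_h,0,t)-y(t)|\le R_1r$ for $|x_h|\le Rr$. Let $\phi_0\in C_c^\infty(\R^3)$ be divergence free and equal to $d_1$ on the ball of radius $R_1$, for instance the curl of a truncation of $x_2d_3$. Let $\chi_1\in C_c^\infty(\R)$ satisfy $\chi_1(0)=1$. We set, extending periodically,
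$$\phi(x,t)=\chi(t/r)\,\phi_0\Big(\frac{x-y(t)}r\Big),\qquad\zeta(x,t)=\chi_1(x_3/r)\,\phi(X(x_h,0,t),t).$$
This pair is admissible in (\ref{weakform}). At each time, $\phi$ is supported in a ball of radius $O(r)$ on which $u=\tilde u$. Since $X$ is bi-Lipschitz, $\zeta$ is also supported in a ball of radius $O(r)$. Moreover,
$$|\nabla\phi|+|\nabla\zeta|\lesssim r^{-1},\qquad|\phi_t|\lesssim r^{-1}(1+|\dot y|),\qquad|\zeta_t|\lesssim r^{-1}\big(1+|\dot y|+|v(x_h,0,t)|\big).$$
By (\ref{e}), the last bound gives $\|\zeta_t\|_{L^2(\os)}\lesssim r^{1/2}(1+|\dot y|)+e$.

We insert $\eta=w+\tilde\eta$ in (\ref{weakform}). On the support of $\sigma$ we have $\zeta=\chi(t/r)d_1$. The contribution of $w$ is therefore
$$\int_0^r\!\!\int_\os w_t\cdot\zeta_t-\Sigma(\nabla w):\nabla\zeta=-\int_0^r\!\!\int_\g\sigma\cdot\zeta=-Fr\int_0^1\chi\Theta_0.$$
The initial terms vanish, and the gravity terms are $O(r^4)$. The remaining terms are estimated by H\"older's inequality, (\ref{e}) and (\ref{centre}):
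\begin{align*}
\iint|\tilde u||\phi_t|&\lesssim r^{3/2}\int_0^re\,(1+|\dot y|)\lesssim r^2W^{1/2}+rW,\\
\iint|\tilde u|^2|\nabla\phi|&\lesssim r\int_0^re^2\lesssim rW,\\
\iint|\nabla\tilde u||\nabla\phi|&\lesssim r^{1/2}\int_0^re\lesssim rW^{1/2},\\
\iint|\tilde\eta_t||\zeta_t|+|\nabla\tilde\eta||\nabla\zeta|&\lesssim W^{1/2}\int_0^r\big(r^{1/2}(1+|\dot y|)+e\big)\lesssim r^{3/2}W^{1/2}+r^{1/2}W.
\end{align*}
After division by $r$, we obtain
\begin{equation}\label{lower}
F\lesssim W^{1/2}+r^{-1/2}W+r^3.
\end{equation}

\subsection{Conclusion}

Inserting (\ref{upper}) in (\ref{lower}) and dividing by $F$ gives
$$1\lesssim(r/F)^{1/4}+F^{1/2}+r^3/F.$$
Since $F=r^\theta$ with $0<\theta<1$, the right side tends to $0$ with $r$. This contradiction proves the claim, and with it Theorem \ref{thm3}.\qed

\end{document}
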